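\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newcommand{\dto}{\stackrel{d}{\longrightarrow}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\bX}{\boldsymbol{X}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\step}[1]{\par\smallskip\noindent\emph{Step #1.}\ }

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{A Gumbel law for eigenvalues and stable limits for survival
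probabilities among Bernoulli obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the fluctuations of the lowest eigenvalues of the Laplacian on
$\ZZ^d$, $d\ge2$, with hard or soft Bernoulli obstacles of any density. In a
cube of side $L$ they form asymptotically a Poisson process on the scale
$(\log L)^{-1-2/d}$, and the principal eigenvalue has a Gumbel limit. This
answers a question of Ding and Xu. We also obtain stable limits for spatial sums
of survival probabilities, in the regime which Ben Arous, Molchanov and
Ram\'irez left open for $d\ge2$.

Both results come from a point process of clusters in independent blocks.
The main step is to prove that a single cluster is regularly varying, which
amounts to a ratio limit theorem for the Lifshitz tail. Inserting and deleting
lattice hyperplanes gives the slope of the tail on a large scale. Local patterns
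with a very small effect on the eigenvalue then carry this slope down to the
scale of the eigenvalue spacing.
\end{abstract}

\section{Introduction}

Declare each site of $\ZZ^d$ open with probability $p$ and place an obstacle on
every other site. The low eigenvalues of the Laplacian in this medium are
created by rare, nearly spherical regions without obstacles, and they govern the
survival of a random walk. To first order they are well understood, through work
going back to Donsker and Varadhan \cite{DV}; see \cite{Antal,Sz98}. In
particular, the principal eigenvalue in a cube of side $L$ is asymptotic to a
constant times $(\log L)^{-2/d}$. Ding and Xu \cite{DX} proved that the
surviving walk settles in a single ball, and Ding, Fukushima, Sun and Xu
\cite{DFSX} found its distribution there.

Much less is known about fluctuations when $d\ge2$. The scaling limit of the
extremal eigenvalues is posed as an open problem in \cite[Section~1.4]{DX}. Lack
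of information on the tail of the principal eigenvalue also restricts the limit
theorem of Ben Arous, Molchanov and Ram\'irez for averaged survival
probabilities to $d=1$, see \cite[Theorem~3 and Remark~1]{BMR}. The estimates in
\cite{DFSX}, obtained by adding and removing obstacles, compare tail
probabilities but do not give their limiting ratios.

There are sharper results for related models. Biskup and K\"onig \cite{BK}
proved Poisson convergence for potentials with doubly exponential tails, where
an extreme eigenvalue can be moved by shifting the potential. For hard
Poissonian obstacles in $\RR^d$, Sznitman \cite{Sz23} showed that the spectral
gap is at least of order $(\log L)^{-1-2/d}$, by slightly dilating the cloud of
obstacles. A two-valued potential on a lattice can be neither shifted nor
dilated. The obstruction is real, since for hard obstacles on $\ZZ$ there is no
Gumbel limit, see Remark~\ref{rem:d1}.

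The goal of this article is to show that lattice effects disappear as soon as
$d\ge2$. We prove that there are constants $E_L$, and $\tau_L$ of order
$(\log L)^{1+2/d}$, such that the eigenvalues $\lambda_1\le\lambda_2\le\cdots$
in the cube satisfy
\[
 \PP\big(\tau_L(E_L-\lambda_1)\le s\big)\to\exp(-e^{-s}),\qquad s\in\RR .
\]
Moreover, the points $\tau_L(E_L-\lambda_k)$ converge to a Poisson process,
jointly with the positions and shapes of the eigenfunctions. This is
Theorem~\ref{thm:pp} in Section~\ref{sec:pp}. In Section~\ref{sec:sums} we
deduce stable limits for sums of survival probabilities.

We state the block limits in the language of Basrak, Planini\'c and Soulier \cite{BPS}, extended to
random fields in \cite{BP}. A whole block of the medium is recorded as one point
in a space of functions modulo shifts. Regular variation of one block gives a
Poisson limit for all the blocks, and extremes and sums are read off from this
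limit. In \cite{BPS} regular variation is inherited from an assumption on the
underlying sequence. Here it has to be proved, and this is done in
Section~\ref{sec:clusters}. We first use hyperplanes to change the volume of the
open region by amounts comparable to its surface. We then show that its boundary
carries many copies of a pattern with two states of almost equal effect.
Deriving a ratio limit from the exchange of two abundant patterns is an idea of
Kesten \cite{Kesten}. In our case the effect of an exchange depends on the whole
configuration, and the hyperplane estimate is needed both to find the patterns
and to identify the limit. Proofs of auxiliary results are collected in
Section~\ref{sec:lemmas}.

We now fix the model and the notation. Let $d\ge2$, $p\in(0,1)$,
$b\in(0,\infty]$ and $\nu=\log(1/p)$. In the configuration $\omega$ the sites
are open independently with probability $p$. Put $V=0$ on open sites and $V=b$
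on obstacles. For finitely supported $f$ on $\ZZ^d$ let
\[
 \cE(f)=\|\nabla f\|^2+\sum_xV(x)f(x)^2,\qquad
 \|\nabla f\|^2=\sum_{\{x,y\}:\,x\sim y}(f(x)-f(y))^2 ,
\]
where $\infty\cdot0=0$ and $\|\cdot\|$ is the $\ell^2$ norm. For a finite set
$A$, let $H_A$ be the operator of this form on the functions supported in $A$
which, if $b=\infty$, vanish on obstacles. Its eigenvalues are
$\lambda_1(A)\le\lambda_2(A)\le\cdots$, with $\lambda_k(A)=\infty$ when $k$
exceeds the dimension.

Let $\kappa_d$ be the volume of the unit ball in $\RR^d$, $\mu_d$ its principal
Dirichlet eigenvalue for $-\Delta$, and $\psi\ge0$ the $L^2$-normalized
eigenfunction, extended by zero. We measure an eigenvalue by its \emph{size}
\[
 v_k(A)=\nu\kappa_d\,(\mu_d/\lambda_k(A))^{d/2},
\]
which is $\nu$ times the volume of a ball with that principal eigenvalue. To a
level $u>0$ we attach
\begin{equation}\label{eq:scales}
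 R=\Big(\frac{u}{\nu\kappa_d}\Big)^{1/d},\qquad E=\frac{\mu_d}{R^2},\qquad
 \tau=\frac{du}{2E},\qquad N=R^{d-1}.
\end{equation}
Thus $v_k>u$ means $\lambda_k<E$. The function $E(u)$ is convex with
$E'(u)=-1/\tau$, and $\tau$ is a constant times $R^{d+2}$.

Let $n_\rho(u)$ be the expected number of eigenvalues below $E$ in a cube with
$\rho^d$ sites. Cubes separated by one layer of sites do not interact, so the
min-max principle and superadditivity give
\begin{equation}\label{eq:ids}
 n(u):=\lim_{\rho\to\infty}\rho^{-d}n_\rho(u)=\sup_\rho\,(\rho+1)^{-d}n_\rho(u).
\end{equation}
This is the integrated density of states below $E$. Positive constants $c,C$
depend only on $d,p,b$ unless stated otherwise, and may change from line to
line. All estimates are meant for large $u$.

\section{Asymptotics of clusters}\label{sec:clusters}

Let $\tilde L^2$ be the quotient of $L^2(\RR^d)$ by translations, with the
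metric $\inf_y\|f(\cdot+y)-g\|_{L^2}$. It plays the role of the space
$\tilde l_0$ of \cite{BPS}. A \emph{block} at level $u$ is a cube $Q$ with
$\rho^d$ sites, where $\rho\sim u^4$. Our statements hold for every such choice
of $\rho$, so they can be applied to the same block at any level $u'\sim u$.

Write $H=H_Q$, $\lambda=\lambda_1(Q)$, $v=v_1(Q)$ and $F(u)=\PP(v>u)$. Let $D$
be the set of sites on which $H$ acts, and let $\phi\ge0$ be a normalized ground
state, chosen by a fixed rule. The \emph{cluster} of the block is
\[
 \bX=\text{the class in $\tilde L^2$ of }\
 y\mapsto e^{v}R^{d/2}\phi(\lfloor Ry\rfloor),
\]
with $\bX=0$ if $D$ is empty. Otherwise its norm is $e^v$.

\begin{theorem}\label{thm:cluster}
As $u\to\infty$, we have $F(u)\sim\rho^dn(u)$ and
\begin{equation}\label{eq:ratio}
 \frac{n(u+s)}{n(u)}\to e^{-s},\qquad s\in\RR .
\end{equation}
Conditionally on $v>u$, $e^{-u}\bX$ converges in distribution in $\tilde L^2$ to
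$P\psi$, where $\PP(P>y)=1/y$ for $y\ge1$.
\end{theorem}

The proof takes up the rest of this section.

\subsection{The shape of a cluster}

Let $\gamma_0=1/(2d+2)$ and partition $\ZZ^d$ into cubic cells of side
$h=\lfloor R^{\gamma_0}\rfloor$. Let $U$ be the union of the cells which lie in
$Q$ and are entirely open, and put
\[
 \cG=\{\nu|U|\le(1+R^{-\gamma_0})u\},\qquad \cA=\cG\cap\{v>u\}.
\]
More generally, call a configuration \emph{regular} if there is some set $U$
with $\nu|U|\le(1+R^{-\gamma_0})u$ such that every site outside $U$ is within
sup-distance $2h$ of an obstacle or of $Q^c$. Configurations in $\cG$ are
regular. The next two lemmas are quantitative forms of familiar facts, cf.\
\cite{Sz98,DX}. They are proved in Section~\ref{sec:lemmas}.

\begin{lemma}\label{lem:fk}
We have $F(u)\ge e^{-u-CN}$ and $\PP(\cG^c)\le\exp(-u-uR^{-\gamma_0}/2)$. In a
regular configuration, every $f\ge0$ supported in $Q$ with $\|f\|=1$ and
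$\cE(f)\le R^{-7/4}$ satisfies
\begin{equation}\label{eq:fk}
 \frac{\nu|U\cap\supp f|}{u}\ge(1-CR^{-1/2})\Big(\frac{E}{\cE(f)}\Big)^{d/2}
 -CR^{-1/4}.
\end{equation}
In such a configuration $v\le(1+CR^{-\gamma_0})u$ and $v_2(Q)\le2u/3$.
\end{lemma}

In particular $\PP(\cA)\sim F(u)$. From now on we work with
$\Phi=\sqrt\tau\,\phi$. In this normalization one unit of energy corresponds to
one unit of $v$.

\begin{lemma}\label{lem:shape}
There is $\gamma_1\in(0,\gamma_0)$ with the following property. On $\cA$ there
is a site $x_0\in Q$ such that, with $B=\{x\in\ZZ^d:|x-x_0|\le R\}$ and
$\Psi(x)=\sqrt\tau R^{-d/2}\psi((x-x_0)/R)$,
\begin{gather}
 |U\triangle B|+\|\nabla(\Phi-\Psi)\|^2+R^{-2}\|\Phi-\Psi\|^2+\sum V\Phi^2
 \le R^{d-\gamma_1},\label{eq:shape}\\
 \sum_{|x-x_0|>R+R^{1-\gamma_1}}\Phi(x)\le R^{-1}.\label{eq:decay}
\end{gather}
\end{lemma}

We record four elementary facts, valid on $\cA$. Put
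$q(f)=\cE(f)-\lambda\|f\|^2$. The eigenvalue equation gives
\begin{gather}
 \Phi(y)\le C\Phi(x)\qquad\text{for }x\in D,\ y\sim x,\label{eq:harnack}\\
 q(\chi\Phi)=\sum_{\{x,y\}:\,x\sim y}(\chi(x)-\chi(y))^2\Phi(x)\Phi(y)
 \qquad\text{for every function }\chi.\label{eq:gs}
\end{gather}
Let $\partial$ be the set of sites adjacent to an obstacle or to $Q^c$. Summing
the eigenvalue equation over $D$, and using \eqref{eq:harnack} and
\eqref{eq:decay}, we get
\begin{equation}\label{eq:flux}
 \sum_{x\in\partial}\Phi(x)\le C\lambda\sum_x\Phi(x)\le CN .
\end{equation}

Finally, let $\omega'$ be another configuration, with form $\cE'$, and put
$q'(f)=\cE'(f)-\lambda\|f\|^2$, where $\lambda$ still refers to $\omega$. If $f$
is supported in $A$ and $\|f\|^2=\tau(1+O(R^{-\gamma_0}))$, then for every real
$Y$
\begin{equation}\label{eq:test}
 q'(f)\le-Y\quad\Longrightarrow\quad
 v_1(A)(\omega')\ge v+Y-CR^{-\gamma_0}|Y| .
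\end{equation}
Indeed, the new eigenvalue is at most $\lambda-Y/\|f\|^2$. The size is a convex
function of the eigenvalue, and its derivative at $\lambda$ is
$-\tau(1+O(R^{-\gamma_0}))$.

\subsection{The tail on the surface scale}

\begin{proposition}\label{prop:slice}
There is $\gamma\in(0,1)$ such that
\[
 F(u+S)\le\exp(-S+NR^{-\gamma})\,F(u)\qquad\text{for all }|S|\le cN .
\]
\end{proposition}

\begin{proof}
\step1 We begin with an identity for the ball. Take $x_0=0$, regard $\Psi$ as a
function on $\RR^d$, and let
$\Sigma_j=\{x'\in\RR^{d-1}:j^2+|x'|^2<R^2\}$. By Rellich's identity, the
integral of $|\nabla\psi|^2$ over the unit sphere is $2\mu_d$. With
\eqref{eq:scales} this gives $|\nabla\Psi|^2=\nu$ on the sphere of radius $R$.
The vector field
\[
 2\,\partial_1\Psi\,\nabla\Psi-(|\nabla\Psi|^2-E\Psi^2)e_1
\]
is divergence free in the ball, and on the sphere it has the same normal
component as $\nu e_1$. Apply the divergence theorem to the part of the ball
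where the first coordinate exceeds $j$. Writing $\nabla'$ for the gradient in
$x'$, we obtain
\begin{equation}\label{eq:stress}
 \int_{\Sigma_j}\big((\partial_1\Psi)^2-|\nabla'\Psi|^2+E\Psi^2\big)(j,x')\,dx'
 =\nu|\Sigma_j| .
\end{equation}

\step2 As $j$ runs through $[R/4,3R/4]$, $\nu|\Sigma_j|$ runs through an
interval $[c_1N,c_2N]$. Fix $S$ in this interval, and put
$\theta=R^{-\gamma_1/4}$ and $M=\lceil\theta^{-1/4}\rceil$.

Take $\omega\in\cA$ and use coordinates in which $x_0=0$. Let $f$ be the
restriction of $\Phi$ to $\{|x|\le R+R^{1-\gamma_1}\}$. By
\eqref{eq:decay}--\eqref{eq:gs}, $q(f)\le1$, and \eqref{eq:shape} holds for $f$
up to a constant factor. Write $f_i=f(i,\cdot)$ and
\[
 q(f)=\sum_i\big(\|f_{i+1}-f_i\|^2+q_i(f_i)\big),\qquad
 q_i(g)=\|\nabla'g\|^2+\sum V(i,\cdot)g^2-\lambda\|g\|^2 .
\]
Averaging over an interval of length $\theta R$, we find an integer
$j\in[R/4,3R/4]$ with two properties. First,
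$\nu|\Sigma_j|=S+O(\theta N)$. Second, the slices $j\le i\le j+2M$ and the edges
touching them contribute at most $CM\theta^3N\le\theta N$ to \eqref{eq:shape}.

Define $\zeta(x')=\partial_1\Psi(j,x')$ at those lattice points $x'\in\Sigma_j$
for which $(i,x')$ is open for all $j\le i\le j+2M$, and $\zeta=0$ elsewhere.
Only $O(\theta N)$ lattice points of $\Sigma_j$ are excluded. Inside the ball,
the first derivatives of $\Psi$ are $O(1)$ and its second derivatives are
$O(1/R)$. Hence $\|\zeta\|^2\le CN$ and, for $j\le i\le j+2M$,
\[
 \|f_{i+1}-f_i-\zeta\|^2+\|\nabla'\zeta\|^2\le C\theta N,\qquad
 \|\nabla'f_i\|^2+R^{-2}\|f_i\|^2\le CN .
\]
Since $\zeta$ vanishes on the obstacles of these slices, it follows that
\begin{equation}\label{eq:transv}
 q_i(f_i+s\zeta)=q_i(f_i)+O(\sqrt\theta N),\qquad |s|\le1 .
\end{equation}
Comparing sums with integrals in \eqref{eq:stress}, we also have
\begin{equation}\label{eq:stress2}
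 \|\zeta\|^2-q_i(f_i)=S+O(\sqrt\theta N),\qquad i=j,\ j+1 .
\end{equation}

\step3 Insert a new slice after slice $j$, moving the later slices by $e_1$.
Require the new slice to be open on the $j$th section of the ball
$\{|x|\le R+R^{1-\gamma_1}\}$, and leave it arbitrary elsewhere. Define
\[
 f'_i=f_i\quad(i\le j),\qquad
 f'_{i+1}=f_i+\big(1-\tfrac{i-j}{M}\big)_+\zeta\quad(i\ge j).
\]
There is one new increment between slices, equal to $\zeta$, and the next $M$
increments are each reduced by $\zeta/M$. The sum of their squared norms
therefore changes by $\|\zeta\|^2-2\|\zeta\|^2+O(\sqrt\theta N+N/M)$. The new
slice contributes at most $q_j(f_j+\zeta)$. By \eqref{eq:transv} and
\eqref{eq:stress2},
\[
 q'(f')\le-S+C(M\sqrt\theta+1/M)N\le-S+C\theta^{1/4}N .
\]

Alternatively, delete slice $j+1$ and define
\[
 f'_i=f_i\quad(i\le j),\qquad
 f'_{i-1}=f_i-\big(1-\tfrac{i-j-2}{M}\big)_+\zeta\quad(i\ge j+2).
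\]
Two increments close to $\zeta$ are replaced by one, the next $M$ increments
each grow by $\zeta/M$, and the term $q_{j+1}(f_{j+1})$ disappears. Thus
$q'(f')\le S+C\theta^{1/4}N$.

In both cases $\|f'\|^2=\tau(1+O(1/R))$ and $f'$ is supported in
$A=\{|x|\le2R\}$. By \eqref{eq:test}, the new configuration has
$v_1(A)>u\pm S-C\theta^{1/4}N$, with the plus sign for insertion.

\step4 There are at most $R^C$ pairs $(x_0,j)$. One of them therefore occurs on
an event $\cB\subset\cA$ with $\PP(\cB)\ge R^{-C}F(u)$. Deletion of a fixed
slice preserves $\PP$, and the result is independent of the deleted slice.

A slice is open on the section required for insertion with probability at least
$e^{-S-C\theta N}$. On $\cB$, slice $j+1$ has at most $C\theta N$ obstacles in
$\Sigma_j$, and a slice has this property with probability at most
$e^{-S+C\theta N\log R}$. Since $A$ fits in a translate of $Q$, Step~3 gives
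\[
 F(u\pm S-C\theta^{1/4}N)\ge\exp(\mp S-C\theta^{1/4}N)\,F(u).
\]
For $S$ in a slightly smaller interval, the shift on the left can be absorbed
into $S$. Combining one step up with one step down, we get
$F(u+S)\ge\exp(-S-C\theta^{1/4}N)F(u)$ for all $|S|\le cN$. Exchanging the roles
of $u$ and $u+S$ proves the claim for any $\gamma<\gamma_1/16$.
\end{proof}

We will use the proposition through a counting argument. Let $\cB$ be a set of
configurations in $Q$, and let $|S|\le cN$. Suppose that to each $\omega\in\cB$
we assign a set $\cM(\omega)\subset\{v>u+S\}$ with
$\PP(\cM(\omega))\ge e^{G}\PP(\omega)$, and that no configuration belongs to
more than $e^{G'}$ of these sets. Summing over $\omega$ gives
\begin{equation}\label{eq:count}
 \PP(\cB)\le\exp(G'-G-S+NR^{-\gamma})\,F(u).
\end{equation}
An event will be called \emph{negligible} if its probability is $o(F(u))$.

\subsection{Switches}

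Set
\[
 \ell=\lceil(\log\log R)^2\rceil,\qquad r=\lceil\log R\rceil,\qquad
 \eta=1/\log R,\qquad \delta=\gamma/5 .
\]
Every power of $\ell$ is $o(\log R)$, whereas $e^{-c\ell}$ is smaller than every
power of $\eta$. Consider the lattice cubes $I_z=z+[-\ell,\ell]^d$ and
$K_z=z+[-3\ell,3\ell]^d$. We call $z$ a \emph{switch} if $K_z\subset Q$ and
\begin{itemize}
\item[-] all sites of $K_z\setminus I_z$ are open;
\item[-] the sites $z+ie_1$, $1\le i\le\ell$, are open;
\item[-] all other sites of $I_z\setminus\{z\}$ are obstacles.
\end{itemize}
The site $z$ itself may be open or closed, that is, an obstacle. It lies at the
end of a narrow channel, whose \emph{mouth} is $z+(\ell+1)e_1$. Let
$\partial I_z$ be the set of sites outside $I_z$ with a neighbour in $I_z$. The
following two lemmas are proved in Section~\ref{sec:lemmas}.

\begin{lemma}\label{lem:switch}
Distinct switches are at sup-distance more than $4\ell$, and opening or closing
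switches does not change the set of switches. There are deterministic functions
$g_z^\lambda\ge0$ on $\partial I_z$, $0\le\lambda\le E$, with the following
properties, where $g_z=g_z^0$.
\begin{itemize}
\item[(i)] We have $\|g_z\|\le e^{-c\ell}$, $g_z\ge e^{-C\ell}$ at the mouth,
and $g_z^\lambda=(1+O(1/R))g_z$ pointwise.
\item[(ii)] Let $\omega\in\cA$, and let $\omega'$ be obtained by closing a set
$T$ of open switches. There is $f\ge0$ in the domain of the new operator $H'$,
equal to $\Phi$ outside $\bigcup_{z\in T}I_z$, such that
$\|f\|^2=\tau(1+O(1/R))$ and
\[
 (H'-\lambda)f=\sum_{z\in T}\langle g_z^\lambda,\Phi\rangle\,g_z^\lambda .
\]
The same holds, with a minus sign, for opening a set of closed switches.
\end{itemize}
\end{lemma}

\begin{lemma}\label{lem:quasi}
Let $\omega^*$ be a regular configuration, with operator $H^*$ and ground state
$\Phi^*\ge0$, $\|\Phi^*\|^2=\tau$. Let $W$ be the set of sites within
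sup-distance $2r$ of an obstacle of $\omega^*$. Suppose that $\lambda\le E$,
that $f\ge0$ satisfies $\|f\|^2=\tau(1+O(1/R))$, and that
$\xi=(H^*-\lambda)f$ is supported in $W$ with $\|\xi\|^2\le N$. Then, for some
$\sigma=1+O(R^{-1/2})$,
\[
 \|(f-\sigma\Phi^*)\one_W\|\le(\log R)^C\|\xi\| .
\]
\end{lemma}

The \emph{influence} of a switch is $a_z=\langle g_z,\Phi\rangle^2$. Every site
of $\partial I_z$ except the mouth is adjacent to an obstacle of $I_z$. Let
$y_z$ maximize $\Phi$ among these sites, and let $x_z$ be the adjacent obstacle.
Every site of $K_z\cap D$ is joined to the mouth by a path in $D$ of length
$O(\ell)$. So on $\cA$, \eqref{eq:harnack} and \eqref{eq:flux} give
\begin{equation}\label{eq:infl}
 e^{-C\ell}\max_{K_z}\Phi\le\sqrt{a_z}\le e^{-c\ell}\Phi(y_z),\qquad
 \sum_z\sqrt{a_z}\le N .
\end{equation}
Let $X=\sum_za_z$ be the total influence. We show next that $X$ is large and
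comes mainly from small terms.

\begin{proposition}\label{prop:many}
On $\cA$, outside a negligible event,
\begin{equation}\label{eq:many}
 \sum_za_z\one_{\{a_z>\eta\}}\le NR^{-2\delta}\qquad\text{and}\qquad
 X\ge NR^{-\delta}.
\end{equation}
\end{proposition}

\begin{proof}
All events below are intersected with $\cA$.

\step1 Put $y=NR^{-2\delta}$. If the first inequality fails, there is a set $T$
of at most $2y\log R$ switches with $\sum_Ta_z\ge y$. Open the obstacles $x_z$,
$z\in T$. Take $f=\Phi$ if $b<\infty$, and
$f=\Phi+(2d)^{-1}\sum_T\Phi(y_z)\one_{\{x_z\}}$ if $b=\infty$. Then
$\tau\le\|f\|^2\le\tau+\cE(\Phi)$, and by \eqref{eq:harnack} and \eqref{eq:infl},
\[
 q'(f)\le-c\sum_T\Phi(y_z)^2\le-2y\log^3R .
\]
By \eqref{eq:test}, we may apply \eqref{eq:count} with $S=y\log^3R$,
$G=-Cy\log R$ and $G'=Cy\log^2R$. The last term counts the possible positions of
the opened sites. So this failure is negligible.

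\step2 Call $z$ a \emph{candidate} if $z+[-r,r]^d\subset Q$ and
$1\le\max_{K_z}\Phi\le\ell^d$. We claim that there are at least $cN$ candidates.

By \eqref{eq:shape}, $Q$ contains the ball of radius $0.9R$ about $x_0$, and at
least $cN$ lines parallel to $e_1$ contain a site within $R/2$ of $x_0$ at which
$\Phi>\ell^d$. From such a site, follow the line in the direction $e=\pm e_1$ of
the more distant face of $Q$. Stop at the first $z$ with
$\max_{K_z}\Phi\le\ell^d$. By \eqref{eq:decay} this takes fewer than $2R$ steps.

There is $x\in K_{z-e}$ with $\Phi(x)>\ell^d$, and $x+e\in K_z$. If $x+e\in D$,
then $z$ is a candidate by \eqref{eq:harnack}. Otherwise $x\in\partial$. By
\eqref{eq:flux} there are at most $CN/\ell^d$ such sites $x$, and each arises
from at most $C\ell^{d-1}$ lines. Only $o(N)$ lines are lost, and the claim
follows.

\step3 We show that most candidates are close to an obstacle. The argument is
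modelled on the nondegeneracy lemma for free boundaries in \cite{AC}. Suppose
that there are $m=\lceil NR^{-\delta}\rceil$ candidates whose cubes
$z+[-r,r]^d$ are disjoint and entirely open. Let $T$ be the union of the
corresponding cubes $z+[-r/2,r/2]^d$.

If $2\cosh s-2=\lambda$, then $(x,i)\mapsto\Phi(x)\cosh(si)$ is discrete
harmonic on $\ZZ^{d+1}$ at every point with $x\in Q$ open. The Harnack
inequality for nonnegative discrete harmonic functions, whose constant is
independent of the scale \cite[Theorem~1.7.2]{Lawler}, gives $\Phi\le C\ell^d$
on $T$. By \eqref{eq:harnack} and \eqref{eq:gs},
\[
 q(\Phi\one_{T^c})\le Cm\ell^{2d}r^{d-1}.
\]
This quantity is unaffected by the configuration on $T$. So let $\cM(\omega)$
consist of all configurations which agree with $\omega$ outside $T$. Then
\eqref{eq:count} applies with $G=cmr^d$, $G'=Cm\log R$ and
$S=-Cm\ell^{2d}r^{d-1}$. Since $d\ge2$, the term $G$ dominates and the event is
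negligible.

Outside this event, at most $Cmr^d=o(N)$ candidates have an entirely open cube
$z+[-r,r]^d$. We discard them, keeping at least $cN$ candidates.

\step4 Classify the remaining candidates $z$ by their residue modulo $2r+1$ and
by the pattern seen in $K_z$. There are $R^{o(1)}$ classes. It is therefore
enough to fix a residue and a pattern $\pi$, and to show that
$\PP(\cB)\le R^{-1}F(u)$, where $\cB$ is the event that $X<NR^{-\delta}$ and
this class has at least $NR^{-\delta/4}$ members. Let $\pi_0$ be the pattern of
an open switch. If $\pi=\pi_0$, then $\cB$ is empty by \eqref{eq:infl}, so
assume $\pi\ne\pi_0$.

Call a site $z$ of the given residue a \emph{slot} if $z+[-r,r]^d\subset Q$, the
pattern in $K_z$ is $\pi$ or $\pi_0$, and $z+[-r,r]^d$ contains an obstacle once
$\pi$ is written in $K_z$. The members of our class are slots. Let $\omega^*$ be
obtained by writing $\pi$ in every slot. The cubes $z+[-r,r]^d$ are disjoint, so
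exchanging $\pi$ and $\pi_0$ in some slots changes neither the set of slots nor
$\omega^*$. The set
\[
 \mathcal L=\{\text{slots $z$ with }\max_{K_z}\Phi^*\ge1/2\}
\]
is then also unchanged by such exchanges.

Let $\omega\in\cB$. Every obstacle removed in passing to $\omega^*$ is within
sup-distance $2r\le h$ of an obstacle of $\omega^*$, so $\omega^*$ is regular.
Let $f$ be $\Phi$ set to zero on $K_z$ for every slot $z$ showing $\pi_0$. Then
$\xi=(H^*-\lambda)f$ is supported on these cubes and their neighbours. By
\eqref{eq:harnack} and \eqref{eq:infl},
\[
 \|\xi\|^2+\|\Phi-f\|^2\le e^{C\ell}X\le NR^{-\delta+o(1)} .
\]
By Lemma~\ref{lem:quasi}, $|f-\sigma\Phi^*|\le1/4$ on $K_z$ for all but
$NR^{-\delta+o(1)}$ slots. Hence $\mathcal L$ contains at least
$NR^{-\delta/4}/2$ members of our class, and at most $NR^{-\delta+o(1)}$ slots
showing $\pi_0$.

Now put $m=\lceil NR^{-\delta/2}\rceil$. Let $\cM(\omega)$ consist of the
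configurations obtained by writing $\pi_0$ in $m$ members of our class which
belong to $\mathcal L$. There are at least $(R^{\delta/4}/3)^m$ choices, and
each changes the probability by a factor of at least $e^{-C\ell^dm}$. So we may
take $G=(\delta/5)m\log R$.

Setting $\Phi$ to zero on the $m$ cubes, and using \eqref{eq:harnack},
\eqref{eq:gs} and \eqref{eq:test}, we may take $S=-C\ell^{3d}m$. A configuration
in $\cM(\omega)$ determines $\mathcal L$ and shows $\pi_0$ in at most $2m$ slots
of $\mathcal L$. We recover $\omega$ by choosing a subset of these slots, so we
may take $G'=2m$. Now \eqref{eq:count} gives
$\PP(\cB)\le e^{-cm\log R}F(u)$, which completes the proof.
\end{proof}

\subsection{Regular variation}

\begin{proof}[Proof of Theorem~\ref{thm:cluster}]
Let $\cA'$ be the part of $\cA$ on which \eqref{eq:many} holds. Then
$\PP(\cA')\sim F(u)$.

\step1 We select many switches of nearly equal influence, without looking at
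their states. Let $\omega^\circ$ be $\omega$ with all switches closed. Let
$\Phi^\circ$ be its ground state, with $\|\Phi^\circ\|^2=\tau$, and put
$a_z^\circ=\langle g_z,\Phi^\circ\rangle^2$. By Lemma~\ref{lem:switch}, given
$\omega^\circ$ the switches are open independently with probability $p$.

Cover $[R^{-3\delta},2\eta]$ by at most $C\eta^{-2}$ consecutive intervals
$[a,(1+\eta)a)$, with left endpoints in that range. Choose, by a fixed rule, an
interval for which the sum of the $a_z^\circ$ lying in it is largest. From now
on $a$ denotes its left endpoint, $\cC$ the corresponding set of switches, and
$k=|\cC|$. These are functions of $\omega^\circ$. We claim that on $\cA'$
\begin{equation}\label{eq:class}
 \sum_{z\in\cC}|a_z-a|\le2\eta ak,\qquad a^2k\ge c\eta^2NR^{-4\delta}.
\end{equation}

On $\cA'$ the configuration $\omega^\circ$ is regular, and $X\le N$ by
\eqref{eq:infl} and \eqref{eq:many}. Apply Lemma~\ref{lem:switch}(ii) to the set
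of all open switches. The resulting $f$ equals $\Phi$ on every $\partial I_z$,
and its residual satisfies $\|\xi\|^2\le e^{-c\ell}X$. Lemma~\ref{lem:quasi}
gives
\[
 \sum_z\big(\sqrt{a_z}-\sigma\sqrt{a_z^\circ}\big)^2\le e^{-c\ell}X .
\]
Since $\sigma=1+O(R^{-1/2})$, the Cauchy--Schwarz inequality yields
\begin{equation}\label{eq:stable}
 \sum_z|a_z-a_z^\circ|\le\eta^4X .
\end{equation}

By \eqref{eq:infl}, the switches with $a_z<2R^{-3\delta}$ contribute at most
$2NR^{-3\delta/2}=o(X)$ to $X$. By \eqref{eq:many}, those with $a_z>\eta$
contribute $o(X)$. By \eqref{eq:stable}, so do those with
$a_z^\circ\notin[a_z/2,2a_z]$. Hence the $a_z^\circ$ in $[R^{-3\delta},2\eta]$
add up to at least $X/3$, and $ak\ge c\eta^2X$. Together with \eqref{eq:stable}
and $a\ge R^{-3\delta}$, this proves \eqref{eq:class}.

\step2 Let $J$ be the number of open switches in $\cC$, and let
$\beta(j)=\binom kjp^j(1-p)^{k-j}$. Put
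\[
 \vartheta(j)=\frac{j-kp}{kp(1-p)a}.
\]
The ratio $\beta(j+1)/\beta(j)=(k-j)p/((j+1)(1-p))$ decreases in $j$. On $\cA'$
we have $a\to0$ and $ak\to\infty$ uniformly. So, uniformly for
$|\vartheta(j)|\le3$,
\begin{equation}\label{eq:binom}
 \log\frac{\beta(j+1)}{\beta(j)}=-a\big(\vartheta(j)+o(1)\big).
\end{equation}

Put $S_*=NR^{-9\delta/2}$. For $|S|\le S_*$ let $m=\lceil S/a\rceil$. By
\eqref{eq:class}, $|m|=o(ak)$, so $\vartheta$ changes by $o(1)$ between $J$ and
$J+m$. Consider the following random move. If $m\ge0$, open $m$ uniformly chosen
closed switches of $\cC$. If $m<0$, close $|m|$ uniformly chosen open ones.

Let $\cB\subset\cA'$ be an event on which $\vartheta(J)\le2$ if $S\ge0$, and
$\vartheta(J)\ge0$ if $S<0$. On $\cB$ the move chooses among at least $ck$
switches. By \eqref{eq:class} and Markov's inequality, with probability at least
$1-C\sqrt\eta$ the chosen set $T$ satisfies
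$\sum_T|a_z-a|\le\sqrt\eta\,|m|a$. The function in Lemma~\ref{lem:switch}(ii)
has
\[
 q'(f)=-\operatorname{sgn}(m)\,(1+O(1/R))\sum_Ta_z .
\]
So for such $T$, by \eqref{eq:test}, the new configuration has
$v>u+S-2\sqrt\eta(|S|+1)$.

Given $\omega^\circ$ and the states of the switches outside $\cC$, the move
sends the uniform law on $\{J=j\}$ to the uniform law on $\{J=j+m\}$. It
therefore sends the measure $\one_\cB\,\beta(J+m)\beta(J)^{-1}\,d\PP$ to a
measure bounded above by $\PP$. We conclude that
\begin{equation}\label{eq:move}
 (1-C\sqrt\eta)\,\EE\Big[\one_\cB\frac{\beta(J+m)}{\beta(J)}\Big]
 \le F\big(u+S-2\sqrt\eta(|S|+1)\big).
\end{equation}

\step3 We use large moves to show that $\vartheta(J)$ is close to $1$. Since
$NR^{-\gamma}=o(S_*)$ and $S_*=o(N)$, Proposition~\ref{prop:slice} bounds the
right-hand side of \eqref{eq:move}, for $S=\pm S_*$, by $e^{-S+o(S_*)}F(u)$.

Fix $\epsilon\in(0,1)$. Take $S=S_*$ and
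$\cB=\cA'\cap\{\vartheta(J)<1-\epsilon\}$. By \eqref{eq:binom} and monotonicity,
$\beta(J+m)/\beta(J)\ge e^{-(1-\epsilon/2)S_*}$ on $\cB$, so $\cB$ is
negligible. Next take $S=-S_*$ and $\cB=\cA'\cap\{\vartheta(J)>1+\epsilon\}$.
Now the ratio is at least $e^{(1+\epsilon/2)S_*}$, and $\cB$ is again
negligible.

\step4 Finally take $S=s$ fixed and
$\cB=\cA'\cap\{|\vartheta(J)-1|\le\epsilon\}$, so that $\PP(\cB)\sim F(u)$.
Since $ma=s+o(1)$, \eqref{eq:binom} and \eqref{eq:move} give
\[
 F(u+s-o(1))\ge e^{-s-\epsilon|s|-o(1)}F(u).
\]
As $F$ is monotone and $s,\epsilon$ are arbitrary,
$\liminf F(u+s)/F(u)\ge e^{-s}$ for every real $s$. Applying this at level $u+s$
with $-s$ in place of $s$, we obtain
\begin{equation}\label{eq:Fratio}
 F(u+s)/F(u)\to e^{-s}.
\end{equation}
Thus, given $v>u$, the norm $e^{v-u}$ converges in distribution to $P$. The
convergence of $e^{-u}\bX$ follows from \eqref{eq:shape}.

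\step5 It remains to compare $F$ with $n$. By Lemma~\ref{lem:fk},
\[
 F(u)\le n_\rho(u)\le F(u)+\rho^d\PP(\cG^c)\sim F(u).
\]
So \eqref{eq:ids} gives $\rho^dn(u)\ge(1-o(1))F(u)$.

For the converse we use the IMS localization formula. Let $w=\lceil u^2\rceil$,
and translate $Q$ along $(\rho-2w)\ZZ^d$. Choose functions $\chi_i$ supported in
the translates, with $\sum\chi_i^2=1$ and increments $O(1/w)$. Then
$\sum_i\|\chi_if\|^2=\|f\|^2$ and
\[
 \sum_i\cE(\chi_if)=\cE(f)+\sum_{\{x,y\}:\,x\sim y}\sum_i
 (\chi_i(x)-\chi_i(y))^2f(x)f(y)\le\cE(f)+Cw^{-2}\|f\|^2 .
\]
By the min-max principle, the number of eigenvalues below $E$ in a large cube is
at most the total number below $E+Cw^{-2}$ in the translates that meet it. Since
$\tau w^{-2}\to0$, we get $n(u)\le(\rho-2w)^{-d}n_\rho(u-o(1))$. In view of
\eqref{eq:Fratio}, $\rho^dn(u)\sim F(u)$, and \eqref{eq:ratio} follows.
\end{proof}

\section{The point process of clusters}\label{sec:pp}

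Let $\Lambda_L=\{1,\dots,L\}^d$ and $u_L=\inf\{u>0:L^dn(u)\le1\}$. By
\eqref{eq:ratio}, $u_L\sim d\log L$ and
\begin{equation}\label{eq:uL}
 L^dn(u_L+s)\to e^{-s},\qquad s\in\RR .
\end{equation}
Let $R_L,E_L,\tau_L$ be the quantities \eqref{eq:scales} at level $u_L$. In
particular,
\[
 \tau_L\sim\frac{d\,(d\log L)^{1+2/d}}{2\mu_d(\nu\kappa_d)^{2/d}} .
\]
Let $\Gamma_1<\Gamma_2<\cdots$ be the points of a unit rate Poisson process on
$(0,\infty)$. Independently, let $T_1,T_2,\dots$ be independent and uniform on
$[0,1]^d$. Write $\phi_1,\phi_2,\dots$ for orthonormal eigenfunctions of
$H_{\Lambda_L}$, in the order of their eigenvalues.

\begin{theorem}\label{thm:pp}
Let $d\ge2$, $p\in(0,1)$ and $b\in(0,\infty]$. There are random sites
$x_{L,k}\in\Lambda_L$ such that, for every $m\ge1$, as $L\to\infty$,
\[
 \Big(\frac{x_{L,k}}L,\ \tau_L\big(E_L-\lambda_k(\Lambda_L)\big)\Big)_{k\le m}
 \dto(T_k,\,-\log\Gamma_k)_{k\le m},
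\]
and, for every $k$,
\[
 \big\|\,|\phi_k|-R_L^{-d/2}\psi\big((\cdot-x_{L,k})/R_L\big)\big\|\to0
 \quad\text{in probability}.
\]
In particular, $\tau_L(E_L-\lambda_1(\Lambda_L))$ has a standard Gumbel limit,
and $\tau_L(\lambda_2(\Lambda_L)-\lambda_1(\Lambda_L))$ has a standard
exponential limit.
\end{theorem}

\begin{proof}
\step1 Let $\rho=\lfloor u_L^4\rfloor$. Fill $\Lambda_L$ with blocks $Q^i$ of
side $\rho$, whose corners $z_i$ lie on a grid of mesh $\rho+1$. Their number is
asymptotic to $(L/\rho)^d$, and their clusters $\bX_i$ are independent. We claim
that
\begin{equation}\label{eq:ppc}
 \sum_i\delta_{(z_i/L,\ e^{-u_L}\bX_i)}\dto
 \sum_{k\ge1}\delta_{(T_k,\ \Gamma_k^{-1}\psi)}
\end{equation}
on $[0,1]^d\times(\tilde L^2\setminus\{0\})$. As in \cite{BPS}, test functions
are bounded and continuous, and vanish when the cluster has small norm. By
Theorem~\ref{thm:cluster} and \eqref{eq:uL}, the intensity measures converge on
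such functions. The Laplace functional of the left-hand side is a product of
factors which tend uniformly to $1$. It therefore converges to that of the
Poisson process on the right.

\step2 Let $\Lambda'$ be the union of the blocks, so that $H_{\Lambda'}$ is the
direct sum of the $H_{Q^i}$. Fix $s$. By Lemma~\ref{lem:fk}, with probability
tending to one every block satisfies $\cG$ at level $u_L+s$, and then only its
principal eigenvalue can have size above $u_L+s$. Also,
$v_k-u_L=\tau_L(E_L-\lambda_k)+o(1)$ when $v_k-u_L$ is bounded. So
\eqref{eq:ppc} and Lemma~\ref{lem:shape} prove the theorem for the eigenvalues
$\lambda'_k$ and eigenfunctions $\phi_k'$ of $H_{\Lambda'}$. We take $x_{L,k}$
to be the site $x_0$ of the block with the $k$th largest size.

\step3 By the min-max principle, $v_k(\Lambda')\le v_k(\Lambda_L)$ for all $k$.
The expected number of sizes above $u_L+s$ in $\Lambda'$ is at least
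$e^{-s}-o(1)$. In $\Lambda_L$ it is at most $(L+1)^dn(u_L+s)=e^{-s}+o(1)$, by
\eqref{eq:ids}. Hence the two numbers are equal with probability tending to one.
Using a fine grid of values of $s$, we get
$\tau_L(\lambda_k'-\lambda_k)\to0$ in probability, where
$\lambda_k=\lambda_k(\Lambda_L)$.

Let $\Pi_k$ and $\Pi'_k$ be the projections onto the first $k$ eigenfunctions of
the two operators. Expanding the $\phi_j'$ in the basis $\{\phi_i\}$ gives
\[
 (\lambda_{k+1}-\lambda_k)\sum_{j\le k}\|\phi_j'-\Pi_k\phi_j'\|^2
 \le\sum_{j\le k}(\lambda_j'-\lambda_j).
\]
The variable $\tau_L(\lambda_{k+1}-\lambda_k)$ has an almost surely positive
limit in distribution. Thus $\|\Pi_k-\Pi_k'\|\to0$ in probability for each $k$.
Taking differences in $k$ shows that $\|\phi_k\mp\phi'_k\|\to0$ for a suitable
sign.
\end{proof}

\begin{remark}\label{rem:d1}
The restriction $d\ge2$ cannot be dropped. If $d=1$ and $b=\infty$, then
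$v_1(\Lambda_L)=\nu(M_L+1)+o(1)$, where $M_L$ is the length of the longest open
run. This stays close to a lattice and has no Gumbel limit.
\end{remark}

\begin{remark}
For $b=\infty$ and $p$ above the site percolation threshold,
Theorem~\ref{thm:pp} also holds for the intersection of $\Lambda_L$ with the
infinite open cluster, which is the setting of \cite{DX}. Indeed, a cell misses
the infinite cluster with probability at most $e^{-ch}$, by planar duality for
$d=2$ and by percolation in slabs \cite{GM} for $d\ge3$. So all cells of $Q$
meet it with probability tending to one. By Harris's inequality this remains
true given the increasing event $\{v>u\}$. On $\cA$, the ground state is carried
by one component of $D$, and this component contains a cell. Thus the $\phi_k'$
live on the infinite cluster with probability tending to one, and Step~3 applies
as before.
\end{remark}

\section{Convergence of sums of survival probabilities}\label{sec:sums}

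Let $(Y_s)$ be the continuous time random walk which jumps across each edge at
rate one, and let $\mathbf E_x$ denote expectation for the walk started at $x$.
Put
\[
 \mathcal S_L(t)=\sum_{x\in\Lambda_L}\mathbf E_x
 \Big[\exp\Big(-\int_0^tV(Y_s)\,ds\Big)\Big].
\]
For hard obstacles, \cite{BMR} locates the thresholds in $L$ for the law of
large numbers and the central limit theorem for this sum. In the notation below
they are $\alpha=1$ and $\alpha=2$. Under the second threshold, \cite{BMR} finds
infinitely divisible limits when $d=1$. For $d\ge2$ the limits are stable.

\begin{theorem}\label{thm:sums}
Let $L,t\to\infty$ with $\tau_L/t\to\alpha\in(0,2)$, and put
$A_L=e^{-tE_L}R_L^d(\int\psi)^2$. If $\alpha<1$, then
\[
 \mathcal S_L(t)/A_L\dto\sum_{k\ge1}\Gamma_k^{-1/\alpha}.
\]
If $1\le\alpha<2$, there are constants $m_L$ such that
\[
 \mathcal S_L(t)/A_L-m_L\dto\lim_{y\to\infty}
 \Big(\sum_{\Gamma_k<y}\Gamma_k^{-1/\alpha}-\int_1^yx^{-1/\alpha}dx\Big).
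\]
In both cases the limit is $\alpha$-stable, with L\'evy measure
$\alpha x^{-\alpha-1}dx$ on $(0,\infty)$.
\end{theorem}

\begin{proof}
Write $u=u_L$ and $\tau=\tau_L$. In this proof constants may depend on $\alpha$
and on the exponent $\varkappa$ below.

\step1 Cover $\Lambda_L$ by disjoint cubes $B$ of side
$\rho=\lfloor u^4\rfloor$ from a grid. Let $B^+$ and $B^-$ be $B$ enlarged and
shrunk by $\lceil u^3\rceil$ on each side. Both are blocks at level $u$. Define
\[
 Z_B=A_L^{-1}\langle\one_{B\cap\Lambda_L},e^{-tH_{B^+}}\one\rangle,\qquad
 s_B=v_1(B^+)-u .
\]
Since $t\le Cu^2$, the walk makes $u^3$ jumps by time $t$ with probability at
most $e^{-u^3}$. Also $L^d/A_L\le e^{Cu}$. Hence
$\mathcal S_L(t)/A_L=\sum_BZ_B+o(1)$.

\step2 By convexity of $E(\cdot)$, we always have
$Z_B\le C\rho^de^{ts_B/\tau}$. Suppose that $s_B>-\log^2u$ and that $B^+$
satisfies $\cG$ at level $u-\log^2u$. By Lemma~\ref{lem:fk}, the eigenvalues
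other than the first contribute $O(e^{-cu})$ to $Z_B$. By
Lemma~\ref{lem:shape}, the normalized ground state has sum
$R_L^{d/2}(\int\psi+o(1))$. In this case, therefore,
\begin{equation}\label{eq:ZB}
 Z_B\le Ce^{ts_B/\tau}.
\end{equation}
By Lemma~\ref{lem:fk}, the expected number of cubes $B^+$ which violate $\cG$ at
this level decays faster than every power of $u$.

For every $\epsilon>0$, iterating \eqref{eq:ratio} and using \eqref{eq:ids}
gives $\sum_B\PP(s_B>s)\le C_\epsilon e^{-(1+\epsilon)s}$ for all $s\le0$. Split
the range of $s_B$ into unit intervals, and use the crude bound on $Z_B$
whenever \eqref{eq:ZB} is not available. For $\varkappa>\alpha$ and $K>0$ we
obtain
\begin{equation}\label{eq:small}
 \limsup_{L\to\infty}\sum_B\EE[Z_B^\varkappa;\,s_B\le-K]\le Ce^{-cK}.
\end{equation}

\step3 Fix $K$. By Theorem~\ref{thm:cluster},
$\PP(v_1(B^-)>u+s)\sim\PP(s_B>s)$ for each $s$, and the first event is contained
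in the second. The cubes $B^-$ are disjoint. It follows that the points $s_B$
converge to the Poisson process $\{-\log\Gamma_k\}$. The expected number of
cubes $B\not\subset\Lambda_L$ with $s_B>-K$ tends to zero.

If $v_1(B^-)>u-K$ and $B^+$ satisfies $\cG$ at level $u-K$, then by
\eqref{eq:fk} and \eqref{eq:shape} the ball of $B^+$ in Lemma~\ref{lem:shape}
meets $B^-$. So, given $s_B>-K$, this ball lies well inside $B$ with probability
tending to one. For $B\subset\Lambda_L$ we then have
$Z_B-e^{s_B/\alpha}\to0$ in conditional probability. Using \eqref{eq:ZB} for the
expectations, we conclude that
\[
 \sum_BZ_B\one_{\{s_B>-K\}}\dto\sum_{\Gamma_k<e^K}\Gamma_k^{-1/\alpha},\qquad
 \sum_B\EE[Z_B;\,-K<s_B\le0]\to\int_1^{e^K}x^{-1/\alpha}dx .
\]

\step4 If $\alpha<1$, then \eqref{eq:small} with $\varkappa=1$ bounds the mean
of $\sum_BZ_B\one_{\{s_B\le-K\}}$. If $\alpha\ge1$, put
$m_L=\sum_B\EE[Z_B;s_B\le0]$. Terms from cubes which do not touch are
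independent, so \eqref{eq:small} with $\varkappa=2$ bounds the variance of the
same sum, up to a factor $3^d$. In both cases we let $K\to\infty$ and apply
\cite[Theorem~4.2]{Bill}.
\end{proof}

\section{Lemmas}\label{sec:lemmas}

We use a simple Poincar\'e inequality. If every site of $W$ is within
sup-distance $j\ge1$ of an obstacle or of $Q^c$, then for $f$ supported in $Q$,
\begin{equation}\label{eq:poincare}
 \|f\one_W\|^2\le Cj^{d+1}\cE(f).
\end{equation}
To see this, join each site of $W$ to such a point by a path of length at most
$dj$, and apply the Cauchy--Schwarz inequality along the path. Each edge and
each endpoint is used at most $Cj^d$ times.

We also use the quantitative Faber--Krahn inequality \cite[Main Theorem]{BDV}.
If $\Omega\subset\RR^d$ is open with finite volume and principal Dirichlet
eigenvalue $\mu(\Omega)$, then
\begin{equation}\label{eq:bdv}
 |\Omega|^{2/d}\mu(\Omega)-\kappa_d^{2/d}\mu_d\ge
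 c\,\inf_{B'}\big(|\Omega\triangle B'|/|\Omega|\big)^2,
\end{equation}
where $B'$ ranges over the balls of volume $|\Omega|$.

\subsection{Volume and shape of the open region}

For $f$ on $\ZZ^d$, let $\hat f(y)$ be $R^{d/2}$ times the multilinear
interpolation of $f$, evaluated at $Ry$. By Jensen's inequality,
$\int|\nabla\hat f|^2\le R^2\|\nabla f\|^2$. The $L^2$ distance between $\hat f$
and $R^{d/2}f(\lfloor R\,\cdot\rfloor)$ is at most $C\|\nabla f\|$.

\begin{proof}[Proof of Lemma~\ref{lem:fk}]
In the absence of obstacles, the function $x\mapsto\psi(x/R')$ on $\ZZ^d$ has
Rayleigh quotient $\mu_dR'^{-2}(1+O(1/R'))$. Thus $v>u$ whenever a given ball of
radius $R+C$ in $Q$ is open, and $F(u)\ge e^{-u-CN}$.

If $\nu|U|>y$, then at least $\lceil y/(\nu h^d)\rceil$ cells of $Q$ are open. A
union bound gives
\[
 \PP(\nu|U|>y)\le\exp\big(-y(1-Ch^{-d}\log R)\big).
\]
Since $h^d\ge cR^{2\gamma_0}$, the bound on $\PP(\cG^c)$ follows.

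Now let $f$ be as in the statement, and put
$A=R^{-1}((U\cap\supp f)+[0,1)^d)$. By \eqref{eq:poincare},
$\|f\one_{U^c}\|^2\le CR^{1/2}\cE(f)$, so $\int_{A^c}\hat f^2\le CR^{-5/4}$. The
open set $\Omega=\{\hat f>R^{-1/2}\}$ therefore satisfies
\begin{equation}\label{eq:Omega}
 |\Omega\setminus A|\le CR^{-1/4},\qquad
 \mu(\Omega)\le(1+CR^{-1/2})R^2\cE(f).
\end{equation}
The first bound is Chebyshev's inequality. The second uses the test function
$(\hat f-R^{-1/2})_+$, whose norm is at least $1-CR^{-1/2}$ because $|A|\le C$.
Since the left-hand side of \eqref{eq:bdv} is nonnegative, \eqref{eq:fk}
follows. Taking $f=\phi$ gives the bound on $v$; if $\lambda>R^{-7/4}$, that
bound is trivial.

If $\lambda_2(Q)\le R^{-7/4}$, there are two nonnegative functions with disjoint
supports and Rayleigh quotients at most $\lambda_2(Q)$. Take the positive and
negative parts of a second eigenfunction orthogonal to $\phi$. If it does not
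change sign, take its absolute value and $\phi$. One of the two supports
contains at most half of $U$, so \eqref{eq:fk} gives $v_2(Q)\le(1/2+o(1))u$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:shape}]
\step1 Take $f=\phi$ in \eqref{eq:Omega}. Then
$|\Omega|\le\kappa_d+CR^{-\gamma_0}$ and $\mu(\Omega)\le\mu_d+CR^{-1/2}$. By
\eqref{eq:bdv}, $\Omega$ differs from some unit ball by volume at most
$CR^{-\gamma_0/2}$. Together with \eqref{eq:Omega} and the upper bound on $|U|$,
this gives $x_0\in Q$ with $|U\triangle B|\le CR^{d-\gamma_0/2}$.

\step2 By \eqref{eq:fk}, every $f\ge0$ supported in $Q\setminus B$ satisfies
$\cE(f)\ge cR^{-2+\gamma_0/d}\|f\|^2$. Put $w=R^{1-\gamma_0/(4d)}$ and
$T(s)=\sum_{|x-x_0|>s}\Phi(x)^2$. For $s\ge R$, apply \eqref{eq:gs} to a radial
function which rises linearly from $0$ to $1$ between the radii $s+1$ and $s+w$.
Since $\lambda\le CR^{-2}$, we obtain
\[
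 T(s+w)\le CR^{-\gamma_0/(2d)}\,T(s).
\]
A bounded number of iterations gives $T(R+Cw)\le\rho^{-d}R^{-2}$. This implies
\eqref{eq:decay} for any $\gamma_1<\gamma_0/(4d)$.

\step3 Restrict $\phi$ to $\{|x-x_0|\le R+Cw\}$, move $x_0$ to the origin, and
interpolate. The result is nonnegative and lies in $H_0^1$ of the ball of radius
$1+\epsilon$, where $\epsilon=Cw/R$. By \eqref{eq:harnack} and \eqref{eq:gs},
its norm is $1+O(1/R)$ and its Dirichlet integral is at most $\mu_d+O(1/R)$.
That ball has principal eigenvalue $\mu_d(1+\epsilon)^{-2}$ and spectral gap at
least $c$. So the function is within $C\sqrt\epsilon$ of $\psi$ in $L^2$. As
$\psi$ is Lipschitz,
\[
 \|\Phi-\Psi\|^2\le C\epsilon R^{d+2}.
\]

Next, $\cE(\Phi)\le E\tau$ and $\|\nabla\Psi\|^2=E\tau+O(N)$. Hence
\[
 \|\nabla(\Phi-\Psi)\|^2+\sum V\Phi^2\le
 CN+2|\langle\nabla(\Phi-\Psi),\nabla\Psi\rangle| .
\]
Let $\Psi_1$ be $\Psi$ mollified at scale $\epsilon^{1/3}R$. Then
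$\|\nabla(\Psi-\Psi_1)\|^2\le C\epsilon^{1/3}R^d$ and
$|\Delta\Psi_1|\le C\epsilon^{-1/3}R^{-1}$. Summation by parts bounds the last
inner product by
\[
 \|\nabla(\Phi-\Psi)\|\,\|\nabla(\Psi-\Psi_1)\|+\|\Phi-\Psi\|\,\|\Delta\Psi_1\|
 \le C\epsilon^{1/6}R^d .
\]
This proves \eqref{eq:shape} for any $\gamma_1<\gamma_0/(24d)$.
\end{proof}

\subsection{The effect of a switch}

\begin{proof}[Proof of Lemma~\ref{lem:switch}]
Let $z,z'$ be switches such that $I_{z'}$ meets $K_z$. Then some corner of
$I_{z'}$ lies in $K_z$. This corner is an obstacle, so it lies in $I_z$. Hence
$I_{z'}\subset K_z$, all corners of $I_{z'}$ lie in $I_z$, and $z=z'$. This
proves the separation. Changing the state of a switch therefore destroys no
switch. It creates none either, since the reverse change would destroy it.

For $0\le\lambda\le E$, let $G^\lambda$ and $\bar G^\lambda$ be the matrices
$(H_{I_z}-\lambda)^{-1}$ with $z$ open and closed respectively, extended by zero
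on hard obstacles. For each open site $x\in I_z$, the site $x+e_2$ is an
obstacle. So in both states the spectrum of $H_{I_z}$ lies in an interval
$[c,C]$ which does not depend on $\ell$. The resolvent identity, valid also for
$b=\infty$, reads
\[
 G^\lambda(x,y)-\bar G^\lambda(x,y)=
 \frac{G^\lambda(x,z)G^\lambda(z,y)}{b^{-1}+G^\lambda(z,z)} .
\]
For $y\in\partial I_z$, let $\bar y$ be its unique neighbour in $I_z$, and set
\[
 g_z^\lambda(y)=G^\lambda(\bar y,z)\,\big(b^{-1}+G^\lambda(z,z)\big)^{-1/2}.
\]

For a suitable constant $C_1$, the nearest neighbour matrix
$1-(H_{I_z}-\lambda)/C_1$ has nonnegative entries and norm at most $1-c$.
Expanding $G^\lambda$ in its powers gives $G^\lambda(x,z)\le Ce^{-c|x-z|}$ and
$G^\lambda(z,z)\ge c$. Keeping a single path in the expansion gives
$G^\lambda(x,z)\ge e^{-C\ell}$, unless $x$ is a hard obstacle. Also
$\|G^\lambda-G^0\|\le CR^{-2}$. These bounds prove (i).

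For (ii), keep $\Phi$ outside the cubes $I_z$, $z\in T$, and solve
$(H'-\lambda)f=0$ inside them. If $z$ is being closed, then for $x\in I_z$,
\[
 \Phi(x)=\sum_{y\in\partial I_z}G^\lambda(x,\bar y)\Phi(y),\qquad
 f(x)=\sum_{y\in\partial I_z}\bar G^\lambda(x,\bar y)\Phi(y)\ge0 .
\]
The function $(H'-\lambda)f$ vanishes outside the sets $\partial I_z$. At
$y\in\partial I_z$ it equals
\[
 \Phi(\bar y)-f(\bar y)=\langle g_z^\lambda,\Phi\rangle\,g_z^\lambda(y).
\]
Opening exchanges the two resolvents and reverses the sign. Finally, by
\eqref{eq:poincare} with $j=1$,
\[
 \big|\|f\|^2-\tau\big|\le C\sum_z\|\Phi\one_{\partial I_z}\|^2
 \le C\cE(\Phi)\le CR^{-2}\tau .\qedhere
\]
\end{proof}

\subsection{Stability of the ground state}

\begin{proof}[Proof of Lemma~\ref{lem:quasi}]
Write $f=\sigma\Phi^*+f^\perp$ with $f^\perp$ orthogonal to $\Phi^*$. Then
$\sigma\ge0$. By Lemma~\ref{lem:fk}, the second eigenvalue of $H^*$ is at least
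$(3/2)^{2/d}E$. Hence, with $\cE^*$ the form of $H^*$,
\[
 \cE^*(f^\perp)\le C\langle f^\perp,(H^*-\lambda)f^\perp\rangle
 =C\langle f^\perp,\xi\rangle\le C\|f^\perp\one_W\|\,\|\xi\| .
\]
By \eqref{eq:poincare}, $\|f^\perp\one_W\|^2\le Cr^{d+1}\cE^*(f^\perp)$.
Combining the two inequalities gives
\[
 \|f^\perp\one_W\|\le Cr^{d+1}\|\xi\|,\qquad
 \|f^\perp\|^2\le CR^2\cE^*(f^\perp)\le Cr^{d+1}R^{d+1}.
\]
Since $\sigma^2\tau=\|f\|^2-\|f^\perp\|^2$, it follows that
$\sigma=1+O(R^{-1/2})$.
\end{proof}

\end{document}
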